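\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}

\begin{document}

\title[Nonlinear Continuum Beck-type Theorems]{Continuum Beck-type Theorems for Analytic Hypersurfaces and Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A75, 28A78}

\begin{abstract}
We show that Beck's theorem has a sharp continuum version for every non-degenerate real-analytic family of hypersurfaces. If the family has $k$ parameters, then a non-concentrated Borel set of dimension $s$ that spans some member spans a set of members of dimension at least $k\min\{s,1\}$, and of positive measure when $s>1$. No curvature condition is needed. We also obtain the sharp Beck-type theorem for geodesics in real-analytic Riemannian manifolds. These results extend the theorems of Orponen--Shmerkin--Wang and Ren for lines and of Bright--Ortiz--Zakharov for hyperplanes.
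\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Beck's theorem \cite{Beck} says that $N$ points in the plane span $\gtrsim N^2$ lines unless a fixed proportion of them are collinear. Beck also treated hyperplanes, where the exact obstructions were later found by Do \cite{Do} and Lund \cite{Lund}. Straightness plays little role in the discrete theory, since the incidence bounds behind it have counterparts for general families of curves \cite{PS}.

For Hausdorff dimension, the first sharp result is due to Orponen, Shmerkin, and Wang \cite{OSW}: a Borel set $X\subset\R^2$ that is not concentrated on a line spans a set of lines of dimension at least $2\min\{\dim X,1\}$. Ren \cite{Ren} settled the case of lines in $\R^n$. Bright, Ortiz, and Zakharov \cite{BOZ} then proved the bound $n\min\{\dim X,1\}$ for hyperplanes. To our knowledge, all earlier results of this kind concern flats. They reach a curved family only if an embedding turns it into a family of flats.

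Here we remove linearity. Let $U\subset\R^n$ and $A\subset\R^k$ be open, with $k\ge2$. Let $F\colon U\times A\to\R$ be real-analytic, with $\nabla_xF$ and $\nabla_aF$ nonzero on $\{F=0\}$. Put
\[
V_a=\{x\in U:F(x,a)=0\},\qquad \Gamma_x=\{a\in A:F(x,a)=0\}.
\]
Points $x_1,\dots,x_k\in V_a$ \emph{span} $V_a$ if the vectors $\nabla_aF(x_i,a)$ are linearly independent. For hyperplanes this is affine independence. Let $\mc P(X)\subset A$ be the set of parameters of the members spanned by points of $X$.

We call the family \emph{non-degenerate} if, for every $x$, the normals $\nabla_xF(x,a)$ span $\R^n$ as $a$ ranges over any nonempty open subset of $\Gamma_x$. In words, the members through a point have no common tangent direction.

\begin{definition}
A Borel set $X\subset U$ is \emph{$s$-non-concentrated}, or $s$-$\mathbf{NC}$, at $x\in U$ if
\[
\dim\big((X\cap K)\setminus\{G=0\}\big)\ge s
\]
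for every closed cube $K$ centered at $x$ and every analytic function $G\not\equiv0$ on $K$.
\end{definition}

For example, if an $s$-Frostman measure vanishes on analytic hypersurfaces, then its support is $s$-$\mathbf{NC}$ at each of its points.

\begin{theorem}\label{thm:main}
Let $\{V_a\}$ be a non-degenerate analytic family with $k$ parameters, and let $s>0$. Suppose that $X$ is $s$-$\mathbf{NC}$ at $k$ points that span a member of the family. Then
\[
\dim\mc P(X)\ge k\min\{s,1\}.
\]
If $s>1$, then $\mc P(X)$ has positive Lebesgue measure.
\end{theorem}

The theorem applies to the unit spheres through $n$ points of $X\subset\R^n$. It also applies to classical enumerative problems. An $s$-dimensional non-concentrated set of circles has $3\min\{s,1\}$ dimensions of circles tangent to three of them, and such a set of lines in $\R^3$ has $4\min\{s,1\}$ dimensions of lines meeting four of them, as soon as there is one non-degenerate real solution.

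The bound cannot be improved for any family. Indeed, $\mc P(X)$ is a countable union of Lipschitz images of subsets of $X^k$, so $\dim\mc P(X)\le k\min\{\dim X,1\}$ whenever $X$ has equal Hausdorff and packing dimension. Non-degeneracy cannot be dropped: the set $\mathbb Q^2\times\R$ is $1$-$\mathbf{NC}$ everywhere, but spans only countably many vertical planes.

Theorem \ref{thm:main} comes from a dichotomy for measures that has no non-concentration hypothesis. The only obstruction is a spanned member of positive mass.

\begin{theorem}\label{thm:measures}
Let $\{V_a\}$ be as above and let $\mu_1,\dots,\mu_k$ be $s$-Frostman measures on $U$. Let $B\subset A$ be a Borel set with $\dim B<k\min\{s,1\}$ or, if $s>1$, any Borel set of measure zero. Then for $\mu_1\times\dots\times\mu_k$-almost every tuple, each $V_a$ with $a\in B$ spanned by the tuple satisfies $\mu_i(V_a)>0$ for some $i$.
\end{theorem}

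This contains the main theorem of \cite{BOZ}; see Remark \ref{rem:BOZ}. The method also works in the opposite codimension. Let $M$ be a real-analytic Riemannian manifold of dimension $n\ge2$. Call a ball $B(o,\rho)\subset M$ \emph{small} if $B(o,100\rho)$ is relatively compact in a strongly convex ball. The geodesic segments crossing a small ball form a manifold of dimension $2n-2$. Let $\mc L(X)$ be the set of those containing two points of $X$.

\begin{theorem}\label{thm:geodesics}
Let $X$ be a Borel subset of a small ball in $M$ with $\dim X>0$, and let $q=\min\{\lceil\dim X\rceil,n-1\}$. Suppose that $\dim(X\setminus\Sigma)=\dim X$ for every connected totally geodesic submanifold $\Sigma$ of dimension $q$. Then
\[
\dim\mc L(X)\ge2\min\{\dim X,n-1\}.
\]
\end{theorem}

This is sharp for the same reason as before. We do not treat intermediate codimensions, and our proofs use analyticity.

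\subsection{Connections to projection theory}

Fixing $k-1$ points leaves a one-parameter pencil of hypersurfaces. Sending a further point to the member of the pencil through it is a nonlinear radial projection, and we show that these projections typically preserve dimension up to $1$.

For lines in the plane this was proved in \cite{OSW}, by bootstrapping the \emph{thin tubes} of Shmerkin--Wang \cite{SW} with the $\eps$-improved Furstenberg estimate of Orponen--Shmerkin \cite{OS}. We follow that strategy. The sharp Furstenberg estimate of Ren--Wang \cite{RW} has been extended to transversal families of curves by Orponen, Py\"or\"al\"a, and Yi \cite{OPY}. The curves that arise here, however, may be tangent to high order. For such curves Zahl \cite{Zahl} proved that a $(\sigma,\sigma)$-Furstenberg set has dimension at least $2\sigma$; see \cite{FLO,Xie} for circles and cinematic families. Bootstrapping requires a strict gain over Zahl's bound, and this is our Key Lemma \ref{lem:key}.

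The projection theorems of Cohen, Shmerkin, Wang, and Zakharov \cite{CSWZ} are sharp for measures that are non-concentrated at most locations and scales, which Frostman measures need not be. On Riemannian manifolds, Iosevich, Liu, and Xi \cite{ILX} proved a radial projection theorem for measures of large dimension.

\subsection{Overview of the proof}

We work in the parameter space, where each point $x$ becomes the hypersurface $\Gamma_x$ and a spanned member becomes an intersection point.

For $k=2$ we have two fractal families of curves. A typical intersection point is $\sigma$-thin if the curves passing within $r$ of it have mass at most $r^{\sigma-o(1)}$. A combinatorial lemma gives this for some $\sigma>0$. If the best $\sigma$ were below $\min\{s,1\}$, we would find a configuration attaining equality in Zahl's bound.

The Key Lemma rules this out. After a blow-up, we apply the estimate of \cite{OS} to tangent lines and find that a point on a curve essentially determines the slope there. Repeating the argument for derivatives shows that the point determines every jet, and hence the curve. There are too many curves for that.

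For $k>2$ we cut by an auxiliary surface that keeps distinct hypersurfaces apart. The case $k=2$ on this surface shows that no dimension is lost on restricting to a typical $\Gamma_{x_k}$, and we induct.

\subsection{Paper outline}

Section \ref{sec:analytic} collects the consequences of analyticity. Section \ref{sec:thin} defines thin hypersurfaces and states the irreducible case, from which Section \ref{sec:reduction} deduces Theorems \ref{thm:main} and \ref{thm:measures}. The Key Lemma is stated in Section \ref{sec:config}, applied in Section \ref{sec:irreducible}, and proved in Section \ref{sec:key}. Section \ref{sec:geodesics} treats geodesics. The appendix states the two incidence theorems that we quote.

\subsection{Notation}

Let $Q_d=[-1,1]^d$, with the supremum norm. We write $\|h\|$ for the supremum of $|h|$ on its domain. A function is analytic on a compact set if it is analytic on a neighborhood of it. Measures are finite and Borel, and $\mu$ is $s$-Frostman if $\mu(B(x,r))\lesssim r^s$.

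A measure \emph{has dimension at least $s$} if its lower local dimension is at least $s$ almost everywhere. Equivalently, it vanishes on sets of dimension less than $s$; equivalently, for each $s'<s$ it is a countable sum of $s'$-Frostman measures. A measure has this property if some Lipschitz image of it does.

\section{Analytic families and irreducible pieces}\label{sec:analytic}

The first lemma is the classical Bautin ideal argument; compare \cite{FY}.

\begin{lemma}\label{lem:analytic}
Let $P$ be a compact subset of an analytic manifold, let $Q\subset\R^d$ be a closed cube or ball, and let $h_p(z)$ be analytic on $P\times Q$. Then the functions $h_p/\|h_p\|$, for $h_p\not\equiv0$, lie in a compact subset $\mc K$ of $C^\infty(Q)$ consisting of nonzero analytic functions. Consequently there is $m\ge1$ such that
\begin{equation}\label{eq:type}
\|\partial^\alpha h_p\|\lesssim_\alpha\|h_p\|,\qquad \|h_p\|\lesssim\max_{|\alpha|\le m}|\partial^\alpha h_p(z)|\qquad(p\in P,\ z\in Q).
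\end{equation}
\end{lemma}

\begin{proof}
Near $(p_0,z_0)$, write $h_p(z)=\sum_\alpha c_\alpha(p)(z-z_0)^\alpha$, where $|c_\alpha|\lesssim R^{|\alpha|}$ on a complex polydisc about $p_0$. The germs of the $c_\alpha$ with $|\alpha|\le m_0$, for some $m_0$, generate the ideal of all the $c_\alpha$. By division with bounds \cite[Ch.~II, \S D, Theorem 2]{GR}, on a smaller polydisc
\[
|c_\alpha(p)|\lesssim R^{|\alpha|}\max_{|\alpha'|\le m_0}|c_{\alpha'}(p)|\qquad\text{for all }\alpha.
\]
By compactness, there are $m_1$ and a convex complex neighborhood $\Omega$ of $Q$ with $\sup_\Omega|h_p|\lesssim\|h_p\|_{C^{m_1}(Q)}$ for all $p$. Thus the functions $h_p/\sup_\Omega|h_p|$ form a normal family whose limits are nonzero. This gives $\mc K$. Each element of $\mc K$ vanishes to finite order at each point, so \eqref{eq:type} follows from the compactness of $\mc K\times Q$.
\end{proof}

\begin{definition}
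A bounded set $\mc F\subset C^\infty([-1,1])$ has \emph{finite type} $m$ if \eqref{eq:type} holds uniformly for the differences of its elements.
\end{definition}

We give $\mc F$ the supremum metric. Taking the $m$-jet at any point embeds $\mc F$ bi-Lipschitzly in $\R^{m+1}$. By Lemma \ref{lem:analytic}, analytic families with a compact parameter set have finite type.

\begin{lemma}\label{lem:curve}
Let $\beta(t)=c(e^{-1/t},e^{-1/t^2},\dots,e^{-1/t^d})$ for $t>0$ and $\beta(t)=0$ for $t\le0$, where $c>0$ is chosen so that $\|\beta\|_{C^1}\le1/20$. No nonzero analytic germ $h(t,b)$ at the origin of $\R\times\R^d$ vanishes identically on the curve $b=\beta(t)$.
\end{lemma}

\begin{proof}
On the curve, as $t\downarrow0$, each of $t,b_1,\dots,b_d$ is eventually smaller than any given power of its predecessor. Write $h=b_d^{\,p}\big(h_1(t,b_1,\dots,b_{d-1})+O(b_d)\big)$ with $h_1\not\equiv0$. Induction on $d$ shows that $|h|$ is comparable to a monomial along the curve.
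\end{proof}

\begin{definition}
A nonzero measure $\mu$ with compact support in $U$ is \emph{irreducible} if, for each $a\in A$, either $\mu(V_a)=0$ or $\supp\mu\subset V_a$.
\end{definition}

For irreducible $\mu$, the set $\{a:\mu(V_a)=0\}$ is open.

\begin{lemma}\label{lem:decomp}
Every measure $\mu$ on $U$ is a countable sum of irreducible restrictions of $\mu$.
\end{lemma}

\begin{proof}
By exhaustion it is enough to find one irreducible restriction of a nonzero $\mu$. Let $K\subset U$ be a closed cube with $\mu(K)>0$. The ring of analytic functions on $K$ is Noetherian \cite{Frisch}. Hence among the sets $K\cap\bigcap_{a\in T}V_a$ of positive measure, with $T\subset A$, there is a minimal one. Restrict $\mu$ to it.
\end{proof}

\section{Thin hypersurfaces}\label{sec:thin}

For $a\in Q_k$, let $\hat a_i\in Q_{k-1}$ be obtained by deleting the $i$th coordinate.

\begin{definition}
A \emph{$k$-chart} consists of closed cubes $K_1,\dots,K_k$ and functions $f^i_x(z)$, analytic on $K_i\times Q_{k-1}$, that are bounded by $\frac12$ and $\frac12$-Lipschitz in $z$. We put
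\[
\Gamma^i_x=\{a\in Q_k:a_i=f^i_x(\hat a_i)\},\qquad d_i(x,x')=\|f^i_x-f^i_{x'}\|.
\]
For a measure $\mu_i$ on $K_i$, we put $\mu_i(a,r)=\mu_i\{x:|a_i-f^i_x(\hat a_i)|\le r\}$.
\end{definition}

Suppose that $x_1,\dots,x_k$ span $V_a$. Choose affine coordinates centered at $a$ in which the $\nabla_aF(x_i,a)$ point along the axes, and dilate. For small cubes $K_i$ centered at $x_i$, the sets $\Gamma_x\cap Q_k$, $x\in K_i$, then form a chart. Non-degeneracy says that $x\mapsto f^i_x$ has injective differential. After shrinking $K_i$ we therefore have
\begin{equation}\label{eq:bilip}
d_i(x,x')\sim|x-x'|.
\end{equation}

In any chart, $\Gamma^1_{x_1},\dots,\Gamma^k_{x_k}$ meet in exactly one point $\Phi(\bar x)$, the fixed point of a $\frac12$-contraction. The map $\Phi$ is analytic. The contraction property gives
\begin{equation}\label{eq:contraction}
|\Phi(\bar x)-a|\sim\max_i|a_i-f^i_{x_i}(\hat a_i)|\qquad(a\in Q_k).
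\end{equation}
Hence the image $\lambda$ of $\mu_1\times\dots\times\mu_k$ under $\Phi$ satisfies
\begin{equation}\label{eq:lambda}
\lambda(B(a,r))\le\prod_i\mu_i(a,2r).
\end{equation}

\begin{definition}
The measures $\mu_1,\dots,\mu_k$ \emph{span $s$-thin hypersurfaces} if, for almost every $\bar x$ and every $i$,
\[
e_i(\bar x):=\liminf_{r\to0}\frac{\log\mu_i(\Phi(\bar x),r)}{\log r}\ge s.
\]
\end{definition}

This is an almost-everywhere form of the thin planes of \cite{BOZ}. By \eqref{eq:contraction}, it is equivalent to the following: for each $i$ and almost every $(x_j)_{j\ne i}$, the image of $\mu_i$ under $x_i\mapsto\Phi(\bar x)$ has dimension at least $s$. In particular, if each $\mu_i$ is a countable sum of pieces, it suffices to check thinness for every choice of pieces.

\begin{theorem}[Irreducible case]\label{thm:irreducible}
In a $k$-chart with $k\ge2$, suppose that $\mu_i(a,0)=0$ for all $i$ and all $a\in Q_k$.
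\begin{enumerate}[label=\textup{(\roman*)}]
\item If $0<s\le1$ and each $\mu_i$ has dimension at least $s$ with respect to $d_i$, then the $\mu_i$ span $s$-thin hypersurfaces. Thus $\lambda$ has dimension at least $ks$.
\item If $s>1$ and each $\mu_i$ is $s$-Frostman with respect to $d_i$, then $\lambda$ is absolutely continuous.
\end{enumerate}
\end{theorem}

\section{Reducing Theorem \ref{thm:main} to the irreducible case}\label{sec:reduction}

\begin{proof}[Proof of Theorem \ref{thm:measures}]
By Lemma \ref{lem:decomp} we may assume that each $\mu_i$ is irreducible. Then $A_0=\{a:\mu_i(V_a)=0\text{ for all }i\}$ is open. The pairs $(\bar x,a)$ for which $a\in A_0$ and $\bar x$ spans $V_a$ are covered by countably many charts that satisfy \eqref{eq:bilip} and have $Q_k\subset A_0$. In each of them Theorem \ref{thm:irreducible} gives $\lambda(B)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
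Take a chart satisfying \eqref{eq:bilip} centered at the $k$ given points. Fix $0<s'<s$, with $s'>1$ if $s>1$. Let $S_i\subset K_i\times K_i$ consist of the pairs of distinct points $(x,x')$ lying in the support of a common irreducible $s'$-Frostman measure supported in $X\cap K_i$.

Call $T\subset S_i$ \emph{large} if no nonzero analytic function on $K_i$ vanishes at the first coordinates of all pairs in $T$. By the $s$-$\mathbf{NC}$ condition, Frostman's lemma, and Lemma \ref{lem:decomp}, $S_i$ is large. By \cite{Frisch}, among the large sets cut out of $S_i$ by analytic equations on $K_i\times K_i$ there is a minimal one, $T_i$.

A union of two sets that are not large is not large. So $T_i$ is \emph{prime}: if a product of two analytic functions vanishes on it, then one factor does. A product $T\times T'$ of prime sets is prime. Indeed, suppose that $G_1G_2$ vanishes on it while $G_1(p_1,p_1')\neq0$ and $G_2(p_2,p_2')\ne0$. For each $p\in T$, one of $G_1(p,\cdot)$, $G_2(p,\cdot)$ vanishes on $T'$. Thus $G_1(\cdot,p_1')G_2(\cdot,p_2')$ vanishes on $T$, which is impossible.

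Consider the functions $E_i=F(x_i',\Phi(x_1,\dots,x_k))$ on $T_1\times\dots\times T_k$. Suppose that $E_i$ vanishes there, and fix $(x_i,x_i')\in T_i$. By largeness, applied one variable at a time, $E_i=0$ for all $x_j\in K_j$, $j\neq i$. Since $\nabla_xF\ne0$, the point $\Phi(\bar x)$ covers an open subset of $\Gamma_{x_i}$ as these $x_j$ vary. Hence $f^i_{x_i}=f^i_{x_i'}$, contradicting \eqref{eq:bilip}.

By primality, all the $E_i$ are nonzero at some common point. Let $\mu_i$ be the irreducible measures attached to it, and let $a=\Phi(\bar x)$. As $x_i'\notin V_a$, we have $\mu_i(V_a)=0$ for every $i$. This persists in a neighborhood of $\bar x$, which has positive product measure. Theorem \ref{thm:measures} now gives $\dim\mc P(X)\ge k\min\{s',1\}$, and positive measure if $s'>1$. Let $s'\uparrow s$.
\end{proof}

\begin{remark}\label{rem:BOZ}
Suppose that $X$ satisfies the weaker non-concentration condition used for hyperplanes in \cite{BOZ}. Their Lemma 2.1 gives Frostman measures on flats $W_i$, vanishing on proper subflats, such that any flats covering $\bigcup W_i$ have dimensions summing to at least $n$. By Lov\'asz's formula for generic hyperplane sections \cite{Lovasz}, a generic hyperplane is then spanned by its intersections with the $W_i$. So some $n$ points of the $W_i$ span a hyperplane containing no $W_i$. This follows from the nonvanishing of finitely many multi-affine determinants, so it holds for almost every tuple drawn from the same flats. Theorem \ref{thm:measures} then yields \cite[Theorem 1.2]{BOZ}.
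\end{remark}

\section{Configurations and the key lemma}\label{sec:config}

We use entropy to organize the pigeonholing, much as Kolmogorov complexity is used in \cite{LS}. Let $\de\to0$ along a sequence, with a probability $\PP$ for each $\de$. We pass to subsequences freely. A \emph{variable} is a random variable $Z$ with $\de^{-O(1)}$ values. Its \emph{information} $\iota(Z)$ is $\log\PP(Z=\zeta)/\log\de$, evaluated at $\zeta=Z$.

A countable collection of variables is \emph{flat} if, for each finite tuple $Z$ from it, $\iota(Z)$ converges in probability to a constant $\HH(Z)$. Then $\HH(Z)$ is the limit of the Shannon entropy divided by $\log(1/\de)$. Thus $\HH(\cdot\mid\cdot)$ and the mutual information $\II(\cdot\,;\cdot\mid\cdot)$ obey the usual identities and inequalities. We say that $W$ \emph{determines} $Z$ if it does so up to $O(1)$ possibilities; then $\HH(Z\mid W)=0$. We use five elementary operations.

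\begin{enumerate}[label=(C\arabic*),leftmargin=3em]
\item \emph{Conditioning.} If $\PP(E)=\de^{o(1)}$, then passing to $\PP(\cdot\mid E)$ changes $\iota(Z)$ by $o(1)$, with conditional probability $1-o(1)$. Indeed, probabilities grow by at most $1/\PP(E)$, and the values whose probability shrinks by $\de^\eta$ have conditional probability at most $\de^\eta$.
\item \emph{Enlarging cells.} If $Z$ is the cell of a random point in a grid of boxes, then in (C1) we may compute $\iota(Z)$ with a fixed dilate of the cell. The cells that are lighter than their dilates by a factor $\de^\eta$ have total probability $O(\de^\eta)$.
\item \emph{Flattening.} Any countable collection can be made flat, keeping countably many prescribed bounds that hold in probability. At stage $n$, pigeonhole the informations of the first $n$ tuples to within $1/n$. This gives events of probability at least $c_n>0$. Condition on such an event, with $\de$ very small in terms of $c_n$.
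\item \emph{Fixing a value.} In a flat collection we may condition on a typical value of $W$. By Markov's inequality the collection remains flat, with entropies $\HH(\cdot\mid W)$.
\item \emph{Limits.} From a sequence of flat collections whose entropies converge, a diagonal choice gives a flat collection with the limiting entropies.
\end{enumerate}

For a random point $Z$ in a bounded subset of Euclidean space and $w\in[0,1]$, let $[Z]_w$ be the dyadic cube containing $Z$ with side in $(\de^w/2,\de^w]$. We apply this to families of finite type through their jets at $0$. Flatness for rational $w$ gives flatness for all $w$, and entropies are Lipschitz in $w$. By (C3), we always assume that the variables under discussion are flat.

\begin{definition}
A \emph{configuration} is a random pair $(f,z)\in\mc F\times[-1,1]$, where $\mc F$ has finite type. The family may depend on $\de$, but its type and constants may not. Put $y^j=f^{(j)}(z)$. We speak of a \emph{$(\sigma,s)$-configuration} if
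\[
\HH([f]_w)\ge sw,\qquad\HH([z]_w\mid[f]_1)\ge\sigma w\qquad(0\le w\le1).
\]
\end{definition}

The next statement translates the theorems of Zahl and Orponen--Shmerkin. It is derived in Appendix \ref{app}.

\begin{prop}\label{prop:base}
Let $0<\sigma\le1$ and $s>0$. In a $(\sigma,s)$-configuration,
\[
\II([f]_1;[z]_1,[y^0]_1)\ge\min\{\sigma,s\}.
\]
The inequality is strict if $\sigma<\min\{s,1\}$ and $\mc F$ consists of affine functions.
\end{prop}

\begin{lemma}[Key Lemma]\label{lem:key}
Let $0<\sigma\le1$ and $s>\sigma$. In every $(\sigma,s)$-configuration:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\II([f]_1;[z]_1,[y^0]_1)>\sigma$, provided that $\sigma<1$;
\item $\II([f]_1;[z]_1,[y^0]_1,[y^1]_{1/3})>\sigma$.
\end{enumerate}
\end{lemma}

\section{The irreducible case}\label{sec:irreducible}

\subsection{A positive exponent}

We begin with an abstract form of an argument of Orponen \cite{Orponen}. Let $\mc S$ be a compact metrizable space with a continuous pseudometric $d$. Let $\Omega$ be a compact metric space, and let $D\colon\Omega\times\mc S\to[0,\infty)$ be continuous and uniformly Lipschitz with respect to $d$. For a probability measure $\mu$ on $\Omega$, put $\mu(\Sigma,r)=\mu\{x:D(x,\Sigma)\le r\}$. Call $\mu$ \emph{dispersed} if there are $N$ and $c\in(0,1)$ such that, for small $r$ and pairwise $r^c$-separated $\Sigma_1,\dots,\Sigma_N$,
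\[
\mu\{x:D(x,\Sigma_l)\le r\text{ for all }l\}\le r^c.
\]

\begin{lemma}\label{lem:heavy}
If $\mu$ and $\nu$ are dispersed, there is $\eta>0$ such that $\mu\times\nu$-almost every $(x,y)$ has the following property. If $r_n\to0$, $\Sigma_n\to\Sigma$,
\[
D(x,\Sigma_n)\le r_n,\qquad D(y,\Sigma_n)\le r_n,\qquad\mu(\Sigma_n,r_n)\ge r_n^\eta,
\]
then $\mu(\Sigma,0)>0$.
\end{lemma}

\begin{proof}
Take $N,c$ valid for both measures, and put $\eta_0=c^2/(4N)$ and $\theta=c^2/2$. Call $\Sigma$ \emph{$r$-heavy} if $\mu(\Sigma,r)\ge r^{\eta_0}$. Let $\mc N$ be a maximal $r^c$-separated set of $r$-heavy elements.

For small $r$ we have $\#\mc N<L:=\lceil Nr^{-\eta_0}\rceil$. Otherwise take $L$ elements of $\mc N$, and let $n(x)$ count those with $D(x,\cdot)\le r$. The mean of $n(x)$ is at least $N$, so the mean of $\binom{n(x)}N\ge n(x)-N+1$ is at least $1$. Dispersion bounds this mean by $L^Nr^c<1$.

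Apply the dispersion of $\nu$ at scale $Cr^c$ to the $N$-tuples from $\mc N$. For $y$ outside a set of measure $O(L^Nr^{c^2})\le r^\theta$ we obtain:
\begin{equation}\label{eq:clusters}
\parbox{0.8\textwidth}{the $r$-heavy $\Sigma$ with $D(y,\Sigma)\le r$ split into at most $N$ clusters of diameter $O(r^{c^2})$.}
\end{equation}

Say that $(x,y)$ has a \emph{crossing} at $r$ if some $\Sigma$ with $D(x,\Sigma),D(y,\Sigma)\le r$ is $r$-heavy but not $r^\theta$-heavy. Fix $y$ satisfying \eqref{eq:clusters}. In each cluster choose, if possible, an element $\Sigma^*$ that is not $r^\theta$-heavy. A crossing forces $D(x,\Sigma^*)\le r^\theta$ for one of them, and such $x$ have measure at most $Nr^{\theta\eta_0}$. Let $\rho_j=2^{-\theta^{-j}}$, so that $\rho_j^\theta=\rho_{j-1}$. By Borel--Cantelli, for almost every $(x,y)$ there is $j_0$ such that \eqref{eq:clusters} holds, and there is no crossing, at each $\rho_j$ with $j\ge j_0$.

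Take $\eta=\theta\eta_0$, and let $\Sigma_n,r_n$ be as in the statement. If $\rho_{j+1}<r_n\le\rho_j$, then $\Sigma_n$ is $\rho_j$-heavy. It is therefore $\rho_i$-heavy for $j_0\le i\le j$. In the limit, $\Sigma$ is $\rho_i$-heavy for all $i\ge j_0$, and $D(x,\Sigma)=D(y,\Sigma)=0$. For a given $y$, by \eqref{eq:clusters}, at most $N$ elements $\Sigma$ (modulo $d=0$) satisfy $D(y,\Sigma)=0$ and are $\rho_i$-heavy for all large $i$. Those with $\mu(\Sigma,0)=0$ account for a null set of $x$.
\end{proof}

\subsection{Two families of curves}\label{sec:k2}

We prove Theorem \ref{thm:irreducible}(i) for $k=2$. Splitting into pieces and lowering $s$ slightly, we may assume that $\mu_1,\mu_2$ are $s$-Frostman probability measures.

Take $\mc S=Q_2$, $\Omega=K_1\sqcup K_2$, and $D(x,a)=|a_i-f^i_x(\hat a_i)|$ for $x\in K_i$. Both measures are dispersed. To see this, let two curves of the same family pass within $r$ of $N$ points that are $r^c$-separated. Their difference $h$ satisfies $|h|\le2r$ at $N$ abscissae that are $r^c/2$-separated. By \eqref{eq:type}, $[-1,1]$ splits into $O(1)$ intervals, on each of which $|h^{(j)}|\gtrsim\|h\|$ for some $j\le m$. For large $N$, one interval contains $m+1$ of the abscissae, and divided differences give $\|h\|\lesssim r^{1-cm}$. For small $c$, these curves thus have mass $O(r^{s/2})\le r^c$.

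Let $\sigma$ be the essential infimum of $\min\{e_1,e_2\}$. Lemma \ref{lem:heavy}, with $\Sigma_n=\Phi(\bar x)$, gives $\sigma>0$. Suppose that $\sigma<s$. By symmetry, assume that $\sigma$ is the essential infimum of $e_2$. Write $a=\Phi(\bar x)$ and $\PP=\mu_1\times\mu_2$.

For each $n$, there is a set of positive probability on which $e_2<\sigma+1/n$ and $\mu_1(a,r)\le C_nr^{\sigma-1/n}$ for all $r\le1$. By Borel--Cantelli, for arbitrarily small dyadic $\de$, the part of this set where $\mu_2(a,\de)\ge\de^{\sigma+1/n}$ has probability at least $(\log\de)^{-2}$. Letting $n\to\infty$, we get events $E$ with $\PP(E)=\de^{o(1)}$ on which
\begin{equation}\label{eq:extremal}
\mu_1(a,r)\le\de^{-o(1)}r^\sigma\quad(r\ge\de),\qquad\mu_2(a,\de)\ge\de^{\sigma+o(1)}.
\end{equation}

Put $f=f^2_{x_2}$ and $z=a_1$, so that $a=(z,y^0)$. Write $\PP(Z)$ for the probability of the observed value of $Z$. By independence and \eqref{eq:contraction},
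\begin{gather*}
\PP([f]_w)\lesssim\de^{sw},\qquad\PP([z]_w\mid[f]_1)\le\mu_1(a,C\de^w),\\
\PP([a]_1\mid[f]_1)\le\mu_1(a,C\de),\qquad\lambda(B(a,C'\de))\ge\mu_1(a,C\de)\,\mu_2(a,\de).
\end{gather*}
Condition on $E$ and use (C1)--(C3). The first line shows that we get a $(\sigma,s)$-configuration. The second line gives
\[
\II([f]_1;[a]_1)=\HH([a]_1)-\HH([a]_1\mid[f]_1)\le\sigma.
\]
As $\sigma<s\le1$, this contradicts Lemma \ref{lem:key}(i).\qed

\subsection{Induction on the number of parameters}\label{sec:induction}

Let $k\ge3$ and fix $i<k$. Write $a=(a_i,a_k,b)$ with $b\in Q_{k-2}$. For a map $\tilde\beta\colon[-2,2]\to\R^{k-2}$ with $\|\tilde\beta\|_{C^1}\le1/10$, consider the surface
\[
S=\{b=\tilde\beta(a_i+a_k)\},
\]
with coordinates $(a_i,a_k)\in Q_2$. By the contraction principle, $\Gamma^i_x\cap S$ is the graph $a_i=g^i_x(a_k)$ of a $\frac12$-Lipschitz function bounded by $\frac12$. The same holds with $i$ and $k$ exchanged.

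\begin{claim}
There is a polynomial $\tilde\beta$ for which $\|g^j_x-g^j_{x'}\|\gtrsim d_j(x,x')$ for $j\in\{i,k\}$ and all $x,x'\in K_j$.
\end{claim}

\begin{proof}
Take $j=i$; the other case is symmetric. Let $\mc K$ be given by Lemma \ref{lem:analytic} for the differences $f^i_x-f^i_{x'}$. Let $\Lambda_x\subset Q_{k-1}$ be the projection of $\Gamma^i_x\cap S$ to the coordinates $(a_k,b)$.

First let $\tilde\beta=\beta$ be as in Lemma \ref{lem:curve}. The functions $t=a_k+f^i_x(a_k,b)$ and $b$ are analytic coordinates near an interior point of $Q_{k-1}$ where they vanish. In these coordinates $\Lambda_x$ is the curve $b=\beta(t)$. Thus $\sup_{\Lambda_x}|h|>0$ for all $h\in\mc K$. By compactness of $K_i\times\mc K$, this supremum is bounded below. The bound persists when $\beta$ is replaced by a $C^1$-close polynomial $\tilde\beta$.

So $|f^i_x-f^i_{x'}|\gtrsim d_i(x,x')$ at some $(a_k,b)\in\Lambda_x$. The contraction
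\[
\zeta\mapsto f^i_{x'}(a_k,\tilde\beta(\zeta+a_k))
\]
therefore moves $g^i_x(a_k)$ by $\gtrsim d_i(x,x')$. Its fixed point is $g^i_{x'}(a_k)$, and the claim follows.
\end{proof}

The functions $g^i,g^k$ form a $2$-chart in which $\mu_i,\mu_k$ satisfy the hypotheses of Theorem \ref{thm:irreducible}(i). By Section \ref{sec:k2}, for almost every $x_k$, the image of $\mu_i$ under
\begin{equation}\label{eq:slice}
x\mapsto\Gamma^i_x\cap\Gamma^k_{x_k}\cap S
\end{equation}
has dimension at least $s$.

Fix $x_k$ for which this holds for all $i<k$, and use $a_1,\dots,a_{k-1}$ as coordinates on $\Gamma^k_{x_k}$. By the contraction principle again, $\Gamma^i_x\cap\Gamma^k_{x_k}$ is a graph $a_i=\tilde f^i_x(b)$, and these functions form a $(k-1)$-chart. No point of this chart lies on a set of its hypersurfaces of positive mass. The point \eqref{eq:slice} is the fixed point of the contraction
\[
(a_i,a_k,b)\mapsto\big(\tilde f^i_x(b),\ f^k_{x_k}(a_i,b),\ \tilde\beta(a_i+a_k)\big),
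\]
so it is a Lipschitz function of $\tilde f^i_x$. Hence $\mu_i$ has dimension at least $s$ in the new chart. By induction, the image of $\mu_i$ under $x_i\mapsto\Phi(\bar x)$ has dimension at least $s$ for almost all values of the other points. This holds for each $i<k$, and for $i=k$ by relabeling. Together with \eqref{eq:lambda}, this proves Theorem \ref{thm:irreducible}(i).\qed

\subsection{Absolute continuity}

Let $\psi$ be a Littlewood--Paley kernel on $\R$, with $\hat\psi$ supported in $\{\frac12\le|\xi|\le2\}$, and put $\psi_\de=\de^{-1}\psi(\cdot/\de)$. The next proof separates tangent from transverse pairs of curves, as in \cite{Bourgain}.

\begin{lemma}\label{lem:smoothing}
Let $\mu$ be an $s$-Frostman measure on a family of finite type, with $s>1$. Then $u_\de(z,y)=\int\psi_\de(y-f(z))\,d\mu(f)$ satisfies $\|u_\de\|_{L^1(Q_2)}\lesssim\de^\kappa$. Here $\kappa>0$ and the implied constant depend only on $s$, $\psi$, the Frostman constant, and the type and its constants.
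\end{lemma}

\begin{proof}
Put $T(f,z,r)=\mu\{g:|(f-g)(z)|\le r,\ |(f-g)'(z)|\le r^{1/3}\}$. We claim that for some $\kappa_0\in(0,1)$ and all $r\le\kappa_0$,
\begin{equation}\label{eq:tangent}
T(f,z,r)\le r^{1+\kappa_0}
\end{equation}
outside a set of $\mu\times\mathrm{Leb}$-measure $r^{\kappa_0}$. Otherwise, let $\kappa_0\to0$ and condition on the events where \eqref{eq:tangent} fails. By (C1)--(C3), this gives a $(1,s)$-configuration, at the scales $r$, with $\HH([z]_1,[y^0]_1,[y^1]_{1/3})\le2$. Since $\HH([z]_1\mid[f]_1)=1$, this contradicts Lemma \ref{lem:key}(ii).

Let $\eps=\kappa_0/4$ and $r=\de^{1-\eps}$. Take a smooth partition of unity $\chi_J$ adapted to boundedly overlapping intervals $J$ of length $r^{2/3}/4$. The intervals containing $\pm1$ contribute $O(r^{2/3})$ to the $L^1$ norm. Call $f$ \emph{good} for $J$ if \eqref{eq:tangent} holds at some $z_J\in J$. The pairs $(f,J)$ that are not good contribute $O(r^{\kappa_0})$.

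The squared $L^2$ norm of the good contribution from $J$ is
\[
\iint\Big(\int\chi_J(z)^2\,\de^{-1}\Psi(h(z)/\de)\,dz\Big)\,d\mu(f)\,d\mu(g),
\]
taken over good $f,g$, where $h=f-g$ and $\hat\Psi=|\hat\psi|^2$. Fix $f$ and its point $z_J$. There are three cases.
\begin{itemize}
\item If $|h'(z_J)|>r^{1/3}$, rescale $J$ to unit length. The phase $h/\de$ then has derivative $\gtrsim\de^{-\eps}$ and bounded higher derivatives. Fourier inversion and integration by parts show that the inner integral is $O(\de^{10})$.
\item If $|h'(z_J)|\le r^{1/3}$ and $|h(z_J)|>r$, then $|h|\ge r/2$ on $J$. The same bound follows from the decay of $\Psi$.
\item The remaining $g$ have mass at most $r^{1+\kappa_0}$, and the inner integral is $O(|J|/\de)$.
\end{itemize}
Summing over $J$, the good part has squared $L^2$ norm $O(r^{1+\kappa_0}/\de)=O(\de^{\kappa_0/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irreducible}(ii)]
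Fix $i$ and put $u_\de(a)=\int\psi_\de(a_i-f^i_x(\hat a_i))\,d\mu_i(x)$. Restrict the $f^i_x$ to the curves $t\mapsto(t,b+\tilde\beta(t))$, $|b|\le9/10$. By Lemma \ref{lem:curve} and compactness, as in Section \ref{sec:induction}, a suitable polynomial $\tilde\beta$ makes all these restrictions preserve $d_i$ up to a constant. By Lemma \ref{lem:analytic} they have finite type uniformly in $b$. Lemma \ref{lem:smoothing} and Fubini's theorem give $\|u_\de\|_{L^1(\frac45Q_k)}\lesssim\de^\kappa$. Note that $\lambda$ is supported in $\frac12Q_k$.

Fix a small $\eps>0$. By part (i), $\lambda$-almost every point lies in one of the sets
\[
E_C=\{a\in\tfrac12Q_k:\mu_j(a,r)\le Cr^{1-\eps}\text{ for all }j,r\}.
\]
Call $a\in E_C$ \emph{$\de$-bad} if $|u_\de|>\de^\eps$ somewhere in $B(a,\de^{1-\eps})$. On $B(a,2\de^{1-\eps})$ we have
\[
|\nabla u_\de|\lesssim\de^{-2}\mu_i(a,4\de^{1-\eps})+1\lesssim\de^{-1-2\eps}.
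\]
So for bad $a$, the integral of $|u_\de|$ over this ball is $\gtrsim\de^{k+(3k+1)\eps}$. Take a maximal disjoint family of such balls. Their doubles cover the bad points, and by \eqref{eq:lambda} each double has $\lambda$-measure $\lesssim\de^{k-2k\eps}$. The bad points thus have measure $\lesssim\de^{\kappa-(5k+1)\eps}$. For small $\eps$, almost every $a\in E_C$ is bad for only finitely many dyadic $\de$.

Fix such an $a$, and let $\pi$ be the image of $\mu_i$ under $x\mapsto f^i_x(\hat a_i)$. Let $\omega\ge\mathbf 1_{[-1,1]}$ be a Schwartz function with compact Fourier support, and put $\omega_r=r^{-1}\omega(\cdot/r)$. For small dyadic $\de$, the function $|\psi_\de*\pi|$ is at most $\de^\eps$ within distance $\de^{1-\eps}$ of $a_i$, and it is $O(1/\de)$ everywhere. Therefore, summing over dyadic $\de$,
\[
\frac{\mu_i(a,r)}r\le\omega_r*\pi(a_i)\lesssim1+\sum_{r\lesssim\de\le1}|\omega_r*\psi_\de*\pi(a_i)|\lesssim_a1.
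\]
This holds for each $i$, so $\lambda(B(a,r))\lesssim_ar^k$ for $\lambda$-almost every $a$. Hence $\lambda$ is absolutely continuous.
\end{proof}

\section{Proof of the key lemma}\label{sec:key}

We suppose that (i) or (ii) of Lemma \ref{lem:key} fails. As in \cite{OS}, we first isolate a range of scales on which the family is regular.

\subsection{Blowing up}

\begin{lemma}\label{lem:window}
Let $h$ be Lipschitz on $[0,1]$, with $h(0)=0$ and $h(w)\ge sw$, and let $\sigma<s$. Put
\[
\mc C=\{w:h(w')-h(w)\ge\sigma(w'-w)\text{ for all }w'\in[w,1]\}.
\]
Then $\mc C$ has a density point $w_0\in(0,\frac13)$ at which $h$ is differentiable and $h'(w_0)\ge s$.
\end{lemma}

\begin{proof}
The function $\rho(w)=\min_{w'\ge w}(h(w')-\sigma w')$ is Lipschitz. It equals $h(w)-\sigma w$ on $\mc C$ and is locally constant elsewhere. Since $\rho(0)=0$ and $\rho(\frac13)\ge(s-\sigma)/3$, we have $\rho'\ge s-\sigma$ on a subset of $\mc C\cap(0,\frac13)$ of positive measure. Almost every point of that subset works.
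\end{proof}

Let $h(w)=\HH([f]_w)$. For a window $J=[w,w+v]$, choose a representative $f_*\in\mc F$ of the cell $[f]_w$ and put $\varphi=\de^{-w}(f-f_*)$. Once we fix a typical value of $[f]_w$, the pair $(\varphi,z)$ is a configuration at the scales $\de^v$, which we call the \emph{blow-up on $J$}. Its type and constants do not depend on $J$. Put
\[
I_J=\II\big([f]_{w+v};[z]_v,[\varphi(z)]_v\bigm|[f]_w\big).
\]
If $h(w+u)-h(w)\ge\sigma u$ for $0\le u\le v$, then Proposition \ref{prop:base} gives $I_J\ge\sigma v$.

The variables $[f]_w,[z]_1,[y^0]_1$ determine $[z]_v$ and $[\varphi(z)]_v$. By the chain rule, for non-overlapping windows,
\begin{equation}\label{eq:chain}
\II([f]_1;[z]_1,[y^0]_1)\ge\sum_JI_J.
\end{equation}
In case (ii) we add $[y^1]_{1/3}$ on the left. We may then add $[\varphi'(z)]_v$ to $I_J$ for any window $J\subset[0,\frac13]$.

Take $w_0$ from Lemma \ref{lem:window} and put $\tau=h'(w_0)>\sigma$. Fix $N$ and let $v$ be small. By the chain rule and $\HH([z]_v)\le v$, one of the $N$ consecutive windows $J=[w,w+v]$ starting at $w_0$ satisfies
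\[
\II([f]_{w+v};[z]_v\mid[f]_w)\le v/N.
\]
As $w_0$ is a density point, there is $w'\in\mc C$ with $w+v\le w'\le w+v+o(v)$. Apply \eqref{eq:chain} to $[0,w]$, $J$, and $[w',1]$. This gives $\sigma\ge\sigma w+I_J+\sigma(1-w')$, so $I_J\le\sigma v+o(v)$.

Now blow up on $J$, let $v\to0$ and then $N\to\infty$, and use (C5). We obtain a configuration, again denoted $(f,z)$, with
\begin{equation}\label{eq:regular}
\HH([f]_w)=\tau w,\qquad\II([f]_1;[z]_1)=0,\qquad g(w):=\HH([z]_w)\ge\sigma w.
\end{equation}
Write $\HH_*$ for entropy conditioned on $[z]_1$, and put $Y^j_w=([y^0]_w,\dots,[y^j]_w)$. In case (i) we have $\sigma<1$ and $\HH_*(Y^0_1)\le\sigma$. In case (ii) we have $\HH_*(Y^1_1)\le\sigma$.

By the independence in \eqref{eq:regular} and Proposition \ref{prop:base},
\[
\HH_*([y^0]_w\mid[f]_v)\ge I_{[v,w]}\ge\sigma(w-v)\qquad(v\le w).
\]
Since $[z]_1$ and $[f]_v$ determine $Y^j_v$, it follows that
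\begin{equation}\label{eq:descent}
\HH_*(Y^j_v,[y^0]_w)\le\sigma w\text{ for some }w\ge v\quad\Longrightarrow\quad\HH_*(Y^j_v)\le\sigma v.
\end{equation}
In particular, in both cases,
\begin{equation}\label{eq:exact}
\HH_*([y^0]_w)=\sigma w\qquad(0\le w\le1).
\end{equation}

\subsection{Tangent lines}

For every $w_*\in(0,1]$ there are $0<v\le u$ with $u+v\le w_*$ and
\begin{equation}\label{eq:uv}
g(u+v')-g(u)\ge\sigma v'\qquad(0\le v'\le v).
\end{equation}
This is clear if $G(w)=g(w)-\sigma w$ vanishes on $[0,w_*]$. Otherwise choose $u_1\le w_*$ with $G(u_1)>0$. Let $u$ be the last point before $u_1$ at which $G=G(u_1)/2$, and let $v=\min\{u,u_1-u\}$.

Fix such $u,v$, and let $j\ge0$. Let $W$ be a tuple that includes $[z]_u$ and $[y^j]_u$ and is determined by $([f]_1,[z]_u)$.

\begin{claim}\label{claim:lines}
Suppose that $\HH_*([y^j]_{u+v},[y^{j+1}]_v\mid W)>\kappa v$ for some $\kappa>0$. Then there is $v_1\in[0,v)$ with
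\[
\Delta:=\HH_*\big([y^j]_{u+v}\bigm|[y^j]_{u+v_1},W\big)\ge\min\{\kappa,\sigma\}(v-v_1).
\]
The inequality is strict if $\sigma<\min\{\kappa,1\}$.
\end{claim}

\begin{proof}
Let $z_*$ and $y_*$ be the left endpoints of $[z]_u$ and $[y^j]_u$. Put $\xi=\de^{-u}(z-z_*)$, and consider the rescaled tangent line
\[
\ell(t)=\de^{-u}\big(f^{(j)}(z_*)-y_*\big)+f^{(j+1)}(z_*)\,t.
\]
Its coefficients are bounded, and $\ell(\xi)=\de^{-u}(y^j-y_*)+O(\de^u)$. Let $v'\le v$. Given $W$ and $[z]_1$, the variables $[\ell]_{v'}$ and $([y^j]_{u+v'},[y^{j+1}]_{v'})$ determine each other. Also $([f]_1,[z]_u)$ determines $([\ell]_v,W)$. By \eqref{eq:regular} and \eqref{eq:uv}, therefore,
\begin{equation}\label{eq:lines}
\II([\ell]_v;[z]_1\mid W)=0,\qquad\HH([\xi]_{v'}\mid[\ell]_v,W)\ge\sigma v'.
\end{equation}

Thus $L(v')=\HH([\ell]_{v'}\mid W)$ satisfies $L(0)=0$ and $L(v)>\kappa v$. Let $v_1$ minimize $L(v')-\kappa v'$ on $[0,v]$; then $v_1<v$. Fix a typical value of $W$ and blow up $(\ell,\xi)$ on $[v_1,v]$. The result is a $(\sigma,\kappa)$-configuration of affine functions. By \eqref{eq:lines}, its mutual information, multiplied by $v-v_1$, is at most
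\[
\II\big([\ell]_v;[z]_1,[y^j]_{u+v}\bigm|[\ell]_{v_1},W\big)\le\HH_*\big([y^j]_{u+v}\bigm|[\ell]_{v_1},W\big)\le\Delta.
\]
Now apply Proposition \ref{prop:base}.
\end{proof}

\subsection{From points to jets}

We show by induction on $j\ge1$ that
\begin{equation}\label{eq:jets}
\HH_*(Y^j_w)\le\sigma w\qquad\text{for some }w>0.
\end{equation}

Let $j=1$. In case (ii) there is nothing to prove. In case (i), apply Claim \ref{claim:lines} to $f$ itself, with $W=([z]_u,[y^0]_u)$. By \eqref{eq:exact}, $\Delta=\sigma(v-v_1)$ for every $v_1$. Since $\sigma<1$, the hypothesis of the claim fails for all $\kappa>\sigma$. Thus $\HH_*([y^0]_{u+v},[y^1]_v)\le\sigma(u+v)$, and \eqref{eq:descent} gives $\HH_*(Y^1_v)\le\sigma v$.

Suppose now that \eqref{eq:jets} holds for some $j\ge1$ at $w_*$. Choose $u,v$ as in \eqref{eq:uv} and put $w=u+v\le w_*$. By \eqref{eq:descent} and \eqref{eq:exact},
\begin{equation}\label{eq:determined}
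\HH_*(Y^j_w\mid[y^0]_w)=0.
\end{equation}
Take
\[
W=\big([z]_u,\ [y^j]_u,\ [f(z_*)]_w,\ [f'(z_*)]_v\big).
\]
Since $w\le2u$, Taylor's formula shows that, given $[z]_1$, the tuple $W$ determines $[y^0]_w$ and is determined by $Y^j_w$. The first fact and \eqref{eq:determined} give $\Delta=0$ for every $v_1$. Claim \ref{claim:lines} then forces $\HH_*([y^{j+1}]_v\mid W)=0$. By the second fact,
\[
\HH_*(Y^{j+1}_v,[y^0]_w)\le\HH_*(Y^j_w)=\sigma w.
\]
So \eqref{eq:descent} gives \eqref{eq:jets} for $j+1$.

Finally, let $m$ be the type of the family. Then $[z]_1$ and $Y^m_w$ determine $[f]_w$. By \eqref{eq:regular} and \eqref{eq:jets}, $\tau w\le\sigma w$ for some $w>0$. This contradicts $\tau>\sigma$ and proves Lemma \ref{lem:key}.\qed

\section{Geodesics}\label{sec:geodesics}

We prove Theorem \ref{thm:geodesics}. Let $U=B(o,\rho)$ be the small ball, with normal coordinates, and fix $q-1<s<\min\{\dim X,q\}$. It suffices to show that $\dim\mc L(X)\ge2s$.

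\subsection{Cones}

For $x\in\overline U$ and a $q$-plane $T\subset T_xM$, the \emph{cone} with vertex $x$ is
\[
\Sigma(x,T)=\exp_x\{v\in T:|v|\le10\rho\}.
\]
Let $\mc S$ be the compact space of pairs $(x,T)$. Put $\Omega=\overline U$, $D(y,\Sigma)=\dist(y,\Sigma)$, and $d(\Sigma,\Sigma')=\sup_y|D(y,\Sigma)-D(y,\Sigma')|$.

\begin{lemma}\label{lem:cones}
Let $\mu$ be $s$-Frostman on $\overline U$. There is $c>0$ such that, whenever $d=d(\Sigma,\Sigma')>0$,
\[
\mu\{y:D(y,\Sigma)\le r,\ D(y,\Sigma')\le r\}\lesssim(r/d)^c.
\]
In particular, $\mu(\Sigma\cap\Sigma')=0$, and $\mu$ is dispersed once normalized.
\end{lemma}

\begin{proof}
Let $\Sigma=\Sigma(x,T)$ and $\Sigma'=\Sigma(x',T')$. For $v\in T$ with $|v|\le10\rho$, put
\[
h(v)=\dist(\exp_{x'}^{-1}\exp_xv,T')^2.
\]
Parametrizing the planes by orthonormal frames, we see that Lemma \ref{lem:analytic} applies to $h$. When $\exp_xv\in B(o,4\rho)$, we have $h(v)\sim\dist(\exp_xv,\Sigma')^2$. By symmetry we may assume that $D(y,\Sigma')=D(y,\Sigma)+d$ for some $y\in\overline U$. The point of $\Sigma$ nearest to $y$ then shows that $\|h\|\gtrsim d^2$. Normalize $\|h\|=1$. The set to be estimated lies within $r$ of $\exp_x\{|h|\le\zeta\}$, where $\zeta\sim r/d$. We may assume that $\zeta$ is small.

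Let $\eps=(s+1-q)/4$ and $\zeta_j=\zeta^{\eps^j}$. By \eqref{eq:type}, at each point of $\{|h|\le\zeta\}$ there is a first $j\in[1,m]$ for which some derivative of order $j$ exceeds $\zeta_j$ in size. With $t=\zeta_{j-1}\gtrsim r$, some derivative $G$ of order $j-1$ then satisfies $|G|\le t$ and $|\partial_lG|>t^\eps$ for some $l$.

The set $\{|G|\lesssim t,\ |\partial_lG|\ge t^\eps/2\}$ meets each line in direction $l$ in length $O(t^{1-2\eps})$. Indeed, $G$ is monotone with slope $\gtrsim t^\eps$ on any segment of length $c't^\eps$ that meets the set. So the points in question are covered by $O(t^{1-2\eps-q})$ balls of radius $t$. They contribute mass $O(t^{2\eps})$. There are $O(1)$ choices of $j,G,l$.
\end{proof}

We choose $s$-Frostman probability measures $\mu,\nu$ with disjoint compact supports in $X$, so that no totally geodesic cone has positive mass for both. Start with any $s$-Frostman measure compactly supported in $X$. If it vanishes on totally geodesic cones, take two restrictions of it. Otherwise let $\mu$ be its restriction to such a cone $\Sigma$, and take $\nu$ on $X\setminus\Sigma$. This works by the hypothesis on $X$ and Lemma \ref{lem:cones}.

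For $\mu$-almost every $x$, all cones with vertex $x$ are $\nu$-null. Indeed, modulo $d=0$ there are only countably many cones $\Sigma$ with $\nu(\Sigma)>0$. The second fundamental form of $\Sigma$ vanishes at each point of $U$ that is the vertex of a cone equivalent to $\Sigma$. If these points had positive $\mu$-measure, they would form a set of dimension greater than $q-1$. By analyticity $\Sigma$ would be totally geodesic, contrary to our choice.

Lemma \ref{lem:heavy} now gives $\eta>0$ such that, for almost every $(x,y)$, there is $r_0>0$ with
\begin{equation}\label{eq:decay}
\nu(\Sigma,r)\le r^\eta\quad\text{whenever $\Sigma$ has vertex $x$ and }D(y,\Sigma)\le r\le r_0.
\end{equation}
The same holds with the roles of $\mu$ and $\nu$ exchanged.

\subsection{Thin geodesics}

Let $\gamma$ be the geodesic through $x$ and $y$, and let $\theta$ be its direction at $x$. Write $\mu(\gamma,r)$ and $\nu(\gamma,r)$ for the masses of its $r$-neighborhood. Let $\sigma$ be the essential infimum of the smaller of their two lower exponents as $r\to0$. By \eqref{eq:decay}, $\sigma\ge\eta$. The law of $\gamma$ gives an $r$-ball about $\gamma$ mass at most $\mu(\gamma,Cr)\nu(\gamma,Cr)$. So it suffices to prove that $\sigma\ge s$.

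Suppose that $\sigma<s$, with the infimum attained by $\mu$. The supports are separated, so the geodesic through two points within $r$ of $\gamma$ is within $O(r)$ of $\gamma$. We may therefore argue exactly as in Section \ref{sec:k2}, with $\nu,\mu$ in place of $\mu_1,\mu_2$ in \eqref{eq:extremal}. After conditioning on events $E$ of probability $\de^{o(1)}$,
\[
h(w):=\HH([x]_w)\ge sw,\qquad\HH([\theta]_w\mid[x]_1)\ge\sigma w,\qquad\II([x]_1;[\gamma]_1)\le\sigma.
\]
We may also arrange that \eqref{eq:decay} holds on $E$ with $r_0=\de^{o(1)}$. Then, given a typical cell $[x]_w$, the probability that $\theta$ is within $r$ of any given $q$-plane is at most $\de^{-o(1)}r^\eta$.

For $J=[w,w+v]$, dilate the cube $[x]_w$ to unit size, and let $\gamma^J$ be the dilated piece of $\gamma$ near it. We record $\gamma^J$ by its direction and its position relative to the cube. Put $I_J=\II([x]_{w+v};[\gamma^J]_v\mid[x]_w)$. Since $[x]_w$ and $[\gamma]_1$ determine $[\gamma^J]_v$, the chain rule gives $\sum_JI_J\le\sigma$ for non-overlapping windows. Given $[x]_{w+v}$, the variables $[\gamma^J]_u$ and $[\theta]_u$ determine each other for $u\le v$. So we may apply Lemma \ref{lem:extract} to the dilated points and geodesics, at scale $\Delta=\de^v$.

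Suppose first that $h(w+u)-h(w)\ge\sigma u$ on $J$. We get a $\sigma$-set of points, each carrying a $\sigma$-set of tubes. Two points at distance $r$ share at most $\Delta^{-o(1)}r^{-\sigma}$ tubes, because they fix the direction to within $O(\Delta/r)$. Hence there are at most $\Delta^{-2\sigma-o(1)}$ triples consisting of two points and a shared tube. By Cauchy--Schwarz there are at least $\Delta^{-2\sigma+o(1)}$ tubes, and so $I_J\ge\sigma v$.

Next take $w_0$ from Lemma \ref{lem:window}, and let $J=[w_0,w_0+v]$ with $v\le w_0$ small. Then $h(w_0+u)-h(w_0)\ge s'u$ on $J$, where $s'=(s+\sigma)/2$. The dilated geodesics are within $O(\de^{w_0})=O(\Delta)$ of straight lines. Lemma \ref{lem:extract} and Theorem \ref{thm:ren} give $I_J\ge(\sigma+\eps)v$, with $\eps>0$ independent of $v$.

Choose $w'\in\mc C$ with $w_0+v\le w'\le w_0+v+o(v)$. The windows $[0,w_0]$, $J$, and $[w',1]$ give $\sigma\ge\sigma+\eps v-o(v)$. This is false for small $v$, and Theorem \ref{thm:geodesics} follows.\qed

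\appendix

\section{From discretized estimates to entropy}\label{app}

Along a sequence $\de\to0$, call a collection of $\de$-cells a \emph{$\sigma$-set} if it has $\de^{-\sigma+o(1)}$ elements, of which at most $\de^{-o(1)}(r/\de)^\sigma$ lie in any ball of radius $r\ge\de$. We use the following two results.

\begin{theorem}[{Zahl \cite[Theorem 1.11$'$]{Zahl}}]\label{thm:zahl}
Let $\mc F$ be a fixed family of finite type $m$, let $0<\sigma\le1$, and let $P\subset\mc F$ represent a $\sigma$-set. For $f\in P$, let $Y(f)$ be the part of the $\de$-neighborhood of its graph lying over a $\sigma$-set of intervals. Then
\[
\Big\|\sum_{f\in P}\mathbf 1_{Y(f)}\Big\|_{(m+1)/m}\le\de^{-o(1)}\big(\de^{2-\sigma}\#P\big)^{m/(m+1)}.
\]
Hence, by H\"older's inequality, $\bigcup_fY(f)$ meets at least $\de^{-2\sigma+o(1)}$ of the $\de$-squares.
\end{theorem}

The last conclusion remains valid if $\mc F=\mc F_n$ varies with $\de=\de_n$, with fixed type and constants. Indeed, for small $c>0$ the single family $\bigcup_n\{4^{-n}(1+cf):f\in\mc F_n\}$ has finite type. We may pass to a subsequence with $4^n=\de_n^{-o(1)}$, and then the rescaling changes all counts by $\de^{o(1)}$.

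\begin{theorem}[{Ren \cite[Theorem 1.8]{Ren}; Orponen--Shmerkin \cite{OS} for $n=2$}]\label{thm:ren}
Let $1\le q\le n-1$, $0<\sigma<q$, $\sigma<s\le n$, and $\eta>0$. There is $\eps>0$ with the following property. Let $P$ be a bounded $s$-set in $\R^n$, and let each $p\in P$ meet every tube in a $\sigma$-set $\mc T(p)$ of $\de$-tubes. Suppose that, for $r\ge\de$, the $r$-neighborhood of any $q$-plane contains at most $\de^{-o(1)}r^\eta\#\mc T(p)$ tubes of $\mc T(p)$. Then $\#\bigcup_p\mc T(p)\ge\de^{-2\sigma-\eps}$ for small $\de$.
\end{theorem}

For $q=1$ the condition on planes is automatic, with $\eta=\sigma$.

\begin{lemma}\label{lem:extract}
Let $Z,T$ be random points with $\HH([Z]_w)\ge sw$ and $\HH([T]_w\mid[Z]_1)\ge\sigma w$ for all $w$, where $s,\sigma>0$. Then there is an $s$-set $P$ of values of $[Z]_1$, and for each $p\in P$ a $\sigma$-set $\mc T(p)$ of values of $[T]_1$ that occur together with $p$, such that
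\[
\#\bigcup_{p\in P}\mc T(p)\le\de^{-\sigma-\II([Z]_1;[T]_1)-o(1)}.
\]
Suppose also that $T$ is a line and that, given a typical value of $[Z]_1$, its direction is within $r\ge\de$ of any $q$-plane with probability at most $\de^{-o(1)}r^\eta$, where $\eta\le\sigma$. Then the $\mc T(p)$ can be chosen to satisfy the condition on planes in Theorem \ref{thm:ren}.
\end{lemma}

\begin{proof}
Call a value of $([Z]_1,[T]_1)$ typical if the informations of $[Z]_w$, $([Z]_1,[T]_w)$, and $[T]_1$ are within $o(1)$ of their limits, for all $w$ in a grid whose mesh tends slowly to zero. Typical pairs have probability $1-o(1)$. Let $P_0$ consist of the $p$ for which they have conditional probability at least $\frac12$, and let $\mc T_0(p)$ be the set of typical partners of $p$. Then
\begin{gather*}
\#P_0=\de^{-\HH([Z]_1)+o(1)},\qquad\#\mc T_0(p)=\de^{-\HH([T]_1\mid[Z]_1)+o(1)},\\
\#\bigcup_p\mc T_0(p)\le\de^{-\HH([T]_1)-o(1)}.
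\end{gather*}
An $r$-ball contains a proportion at most $\de^{-o(1)}r^s$ of $P_0$, and at most $\de^{-o(1)}r^\sigma$ of $\mc T_0(p)$. In the second part, the corresponding bound holds for planes.

Keep each $p$ with probability $\de^{\HH([Z]_1)-s}$ and each value of $[T]_1$ with probability $\de^{\HH([T]_1\mid[Z]_1)-\sigma}$, independently. Only $\de^{-O(1)}$ sets need to be controlled. By Chernoff's inequality, with high probability each retains at most $\de^{-o(1)}(1+\text{its expected size})$ elements, while $P_0$ and each $\mc T_0(p)$ retain at least half their expected size. This gives all the assertions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Apply Lemma \ref{lem:extract} with $Z=f$ and $T=(z,y^0)$. For the first assertion, replace both $\sigma$ and $s$ by $\min\{\sigma,s\}$ and use Theorem \ref{thm:zahl}. For the second, point--line duality turns the affine functions into points of the plane and the squares into tubes through them. Theorem \ref{thm:ren}, with $n=2$ and $q=1$, then gives $\sigma+\II([f]_1;[z]_1,[y^0]_1)\ge2\sigma+\eps$.
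\end{proof}

\begin{thebibliography}{CSWZ26}

\bibitem[Bec83]{Beck} J. Beck, \emph{On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H{o}s in combinatorial geometry}, Combinatorica \textbf{3} (1983).

\bibitem[Bou86]{Bourgain} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. \textbf{47} (1986).

\bibitem[BOZ25]{BOZ} P. Bright, A. Ortiz, and D. Zakharov, \emph{A continuum Beck-type theorem for hyperplanes}, arXiv:2510.10907.

\bibitem[CSWZ26]{CSWZ} A. Cohen, P. Shmerkin, H. Wang, and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem[Do20]{Do} T. Do, \emph{Extending Erd\H{o}s--Beck's theorem to higher dimensions}, Comput. Geom. \textbf{90} (2020).

\bibitem[FLO24]{FLO} K. F\"assler, J. Liu, and T. Orponen, \emph{On the Hausdorff dimension of circular Furstenberg sets}, Discrete Anal. (2024).

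\bibitem[FY97]{FY} J.-P. Fran\c{c}oise and Y. Yomdin, \emph{Bernstein inequalities and applications to analytic geometry and differential equations}, J. Funct. Anal. \textbf{146} (1997).

\bibitem[Fri67]{Frisch} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. \textbf{4} (1967).

\bibitem[GR65]{GR} R. Gunning and H. Rossi, \emph{Analytic functions of several complex variables}, Prentice-Hall, 1965.

\bibitem[ILX19]{ILX} A. Iosevich, B. Liu, and Y. Xi, \emph{Microlocal decoupling inequalities and the distance problem on Riemannian manifolds}, arXiv:1909.05171.

\bibitem[Lov77]{Lovasz} L. Lov\'asz, \emph{Flats in matroids and geometric graphs}, in Combinatorial Surveys, Academic Press, 1977.

\bibitem[Lun18]{Lund} B. Lund, \emph{Essential dimension and the flats spanned by a point set}, Combinatorica \textbf{38} (2018).

\bibitem[LS20]{LS} N. Lutz and D. M. Stull, \emph{Bounding the dimension of points on a line}, Inform. and Comput. \textbf{275} (2020).

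\bibitem[Orp19]{Orponen} T. Orponen, \emph{On the dimension and smoothness of radial projections}, Anal. PDE \textbf{12} (2019).

\bibitem[OPY25]{OPY} T. Orponen, A. Py\"or\"al\"a, and G. Yi, \emph{Furstenberg set theorem for transversal families of functions}, arXiv:2508.19047.

\bibitem[OS23]{OS} T. Orponen and P. Shmerkin, \emph{On the Hausdorff dimension of Furstenberg sets and orthogonal projections in the plane}, Duke Math. J. \textbf{172} (2023).

\bibitem[OSW24]{OSW} T. Orponen, P. Shmerkin, and H. Wang, \emph{Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[PS98]{PS} J. Pach and M. Sharir, \emph{On the number of incidences between points and curves}, Combin. Probab. Comput. \textbf{7} (1998).

\bibitem[Ren23]{Ren} K. Ren, \emph{Discretized radial projections in $\R^d$}, arXiv:2309.04097.

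\bibitem[RW23]{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem[SW25]{SW} P. Shmerkin and H. Wang, \emph{On the distance sets spanned by sets of dimension $d/2$ in $\R^d$}, Geom. Funct. Anal. \textbf{35} (2025).

\bibitem[Xie26]{Xie} X. Xie, \emph{Falconer estimate for circular and cinematic Furstenberg problem}, arXiv:2610.35213.

\bibitem[Zah23]{Zahl} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.

\end{thebibliography}

\end{document}
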